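\documentclass[12pt]{article}
\usepackage[reqno]{amsmath}
\usepackage{amsthm,amssymb}

\newtheorem{THEorem}{Theorem}
\renewcommand{\theTHEorem}{\Alph{THEorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ovl}{\overline}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{center}
{\bf Isolated invariant sets of holomorphic maps on $\CC^k$ and $\PP^k$:\\
periodic points, entropy and the no-cycle property}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 5mm

{\footnotesize We prove that every nonempty isolated invariant set of a holomorphic
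map in $\CC^k$, or of an endomorphism of $\PP^k$, contains periodic points, that their
growth rate is the entropy of the set, and that this entropy does not change under
perturbation. No hyperbolicity is assumed. The same method shows that Axiom A
endomorphisms of $\PP^k$ have no cycles and form an open set, and that every chain
recurrence class is either a hyperbolic periodic orbit or has positive entropy in each
of its neighborhoods.}

\section{Introduction}

The dynamics of an endomorphism of $\PP^k$ has been studied mostly on the support $J_k$
of its measure of maximal entropy. When $k\geq 2$ there can be a great deal of recurrence
outside $J_k$, and much less is known about its organization. In this article we prove
structure theorems for this recurrence. They hold for every endomorphism, and most of them
also hold for maps defined only on an open subset of $\CC^k$.

Our starting point is a class of maps for which a detailed picture exists. A map is
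{\it Axiom A} if its non-wandering set $\Omega$ is compact, hyperbolic and equal to the
closure of the periodic points. For open maps, $\Omega$ is then a finite disjoint union of
compact invariant transitive sets $\Omega_i$, the {\it basic sets} (\cite{j}, Theorem A.3).
Let $W^s(\Omega_i)$ be the set of points whose orbits tend to $\Omega_i$, and
$W^u(\Omega_i)$ the set of points with a backward orbit tending to $\Omega_i$. Write
$\Omega_i\succ\Omega_j$ when $W^u(\Omega_i)\setminus\Omega_i$ meets
$W^s(\Omega_j)\setminus\Omega_j$. A {\it cycle} is a chain
$\Omega_{i_1}\succ\cdots\succ\Omega_{i_m}\succ\Omega_{i_1}$ with $m\geq 1$.

\begin{THEorem}[Jonsson \cite{j}]\label{ThmJ}
A regular polynomial skew product $(p(z),q(z,w))$ on $\CC^2$ is Axiom A if and only if $p$
is hyperbolic and, over the Julia set of $p$ and over its attracting periodic points, the
critical orbits stay at a positive distance from the fiber Julia sets. Such a map has no
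cycles.
\end{THEorem}

Building on this, DeMarco \& Hruska \cite{dh} and Nakane \cite{n} described how critical
orbits accumulate on the saddle basic sets and on their unstable sets. The absence of cycles
is a main tool in \cite{n}. However, Theorem \ref{ThmJ} depends on the invariant fibration.
A smooth Axiom A map can have a cycle, and then $\Omega$ may explode under perturbation
\cite{sm}. Can this happen for an endomorphism of $\PP^k$? And what can be said about the
pieces of the recurrent set when there is no hyperbolicity at all? We approach both
questions by counting periodic points.

Throughout, $X$ is $\CC^k$ or $\PP^k$, with the Euclidean or the Fubini--Study distance,
and $f:U\to X$ is a holomorphic map of one of two types:

\vspace{2mm}
\noindent
(I) $X=\CC^k$, the set $U$ is open and bounded, and $f$ is bounded;

\noindent
(II) $U=X=\PP^k$, and $f$ has degree $d\geq 2$.

\vspace{2mm}
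\noindent
A {\it $\delta$-perturbation} of $f$ is a holomorphic map $g:U\to X$ with
$\sup_U\dist(f,g)<\delta$. A {\it full orbit} is a sequence $(x_j)_{j\in\ZZ}$ with
$f(x_j)=x_{j+1}$. For a compact set $N\subset U$, let $\Inv(N)$ be the union of the full
orbits contained in $N$. If $S=\Inv(N)$ lies in $\Int N$, then $N$ is an
{\it isolating neighborhood} and $S$ is an {\it isolated invariant set}. Attracting sets,
repellers, and the filled Julia sets of polynomial-like and H\'enon maps are isolated.
Moreover, every chain recurrence class has arbitrarily small isolating neighborhoods
(Lemma \ref{LemClass}).

Let $P_n$ be the number of fixed points of $f^n$ in $S$, counted with multiplicity, and let
$h(f|_S)$ be the topological entropy. The case $S=\PP^k$ is classical.

\begin{THEorem}[Gromov \cite{g}, Misiurewicz \& Przytycki \cite{mp}]\label{ThmG}
An endomorphism of $\PP^k$ of degree $d$ has entropy $k\log d$. By B\'ezout's theorem, this
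is the growth rate of the number of its periodic points.
\end{THEorem}

Our main result localizes Theorem \ref{ThmG} to an arbitrary isolated set.

\begin{thm}\label{ThmEntropy}
Let $N$ be an isolating neighborhood with $S=\Inv(N)\neq\emptyset$.

\noindent
$(a)$ The set $S$ contains a periodic point, each $P_n$ is finite, and
$$
h(f|_S)=\limsup_{n\to\infty}\frac1n\log P_n .
$$
$(b)$ The number $e^{h(f|_S)}$ is an algebraic integer, and none of its Galois conjugates
has larger modulus.

\noindent
$(c)$ For every sufficiently small perturbation $g$ of $f$, the set $N$ isolates a nonempty
invariant set of $g$ with the same numbers $P_n$ and the same entropy.
\end{thm}

For H\'enon maps, entropy and periodic points are described in \cite{bls}. The entropy of
polynomial-like and horizontal-like maps is computed in \cite{ds,dns}. Attracting sets in
$\PP^k$ are studied in \cite{d,t1}, and Daurat \cite{da} counted the periodic points of a
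class of attracting sets in $\PP^2$. These works use a trapping region or a product
structure, which supplies a degree and invariant currents. A general isolated set comes with
neither, and to our knowledge even the existence of one periodic point in it is new.

We turn to hyperbolicity. A {\it $\delta$-pseudo-orbit} is a finite or infinite sequence with
$\dist(f(x_j),x_{j+1})<\delta$. Let $R(N)$ be the set of points which lie, for every
$\delta>0$, on a periodic $\delta$-pseudo-orbit contained in $N$. Thus $R(\PP^k)$ is the chain
recurrent set. Let $\Per(N)$ be the set of periodic points in $\Inv(N)$. Given perturbations
$g_0,\dots,g_{n-1}$ of $f$, a {\it closed orbit} of this sequence is a tuple
$(x_j)_{j\in\ZZ/n\ZZ}$ with $g_j(x_j)=x_{j+1}$. Its {\it multiplicity} is that of $x_0$ as a
fixed point of $g_{n-1}\circ\cdots\circ g_0$. It is {\it simple} if the multiplicity is one,
that is, if $1$ is not an eigenvalue of the derivative of this composition at $x_0$.

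\begin{thm}\label{ThmHyp}
For an isolating neighborhood $N$, the following are equivalent.

\noindent
$(a)$ $\ovl{\Per(N)}$ is hyperbolic.

\noindent
$(b)$ $R(N)$ is hyperbolic and equal to $\ovl{\Per(N)}$.

\noindent
$(c)$ For some $\delta>0$, every closed orbit in $N$ of every finite sequence of
$\delta$-perturbations of $f$ is simple.
\end{thm}

In particular, the last assertion of Theorem \ref{ThmJ} needs no fibration. Recall that a
polynomial map of $\CC^k$ of degree $d\geq2$ is {\it regular} if it extends to an endomorphism
of $\PP^k$.

\begin{cor}\label{CorNoCycle}
Let $f$ be an endomorphism of $\PP^k$ of degree $d\geq 2$, or a regular polynomial map of
$\CC^k$. If the closure of the periodic points is hyperbolic, then $f$ is Axiom A and has no
cycles. In both families, Axiom A is an open condition.
\end{cor}

As far as we know, this was not known for endomorphisms of $\PP^2$. For H\'enon maps, Dujardin
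\cite{du} showed by other methods that hyperbolicity of the closure of the saddle points implies
hyperbolicity of the map. Condition $(c)$ of Theorem \ref{ThmHyp} is a holomorphic relative of
the time-dependent stability of Franks \cite{f}.

Nakane's criterion for the accumulation sets (\cite{n}, Theorem 1.2) now has a version for all
Axiom A endomorphisms. Set $A(Y)=\bigcap_m\ovl{\bigcup_{n\geq m}f^n(Y)}$.

\begin{cor}\label{CorAccum}
Let $f$ be an Axiom A endomorphism of $\PP^k$, let $Y$ be compact, and set
$Y_i=Y\cap W^s(\Omega_i)$. Then $A(Y_i)\subset\Omega_i$ if and only if $Y_i$ is closed.
\end{cor}

Theorems \ref{ThmEntropy} and \ref{ThmHyp} together give a dichotomy for arbitrary maps. Two
points belong to the same {\it chain recurrence class} if, for every $\delta>0$, some periodic
$\delta$-pseudo-orbit contains both.

\begin{thm}\label{ThmDich}
$(a)$ Let $N$ be an isolating neighborhood with $S=\Inv(N)\neq\emptyset$. Then $h(f|_S)=0$ if and
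only if $R(N)$ is a finite union of hyperbolic periodic orbits. Otherwise $S$ contains infinitely
many periodic orbits.

\noindent
$(b)$ Let $\cC$ be a chain recurrence class of an endomorphism of $\PP^k$ of degree $d\geq 2$.
Either $\cC$ is a hyperbolic periodic orbit, or every neighborhood of $\cC$ contains infinitely many
periodic orbits and a compact invariant set of positive entropy.
\end{thm}

Taflin \cite{t2} proved that a class contained in the Fatou set is a sink, and that the existence
of a class other than the sinks and the class of $J_k$ forces positive entropy somewhere outside
$J_k$. Theorem \ref{ThmDich} finds entropy and periodic points arbitrarily near the class itself.
Statements of this kind in real dynamics \cite{bc,c} concern $C^1$-generic diffeomorphisms, whereas
ours holds for every map.

Finally, we obtain a postcritical criterion in all dimensions.

\begin{thm}\label{ThmCrit}
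An endomorphism $f$ of $\PP^k$ of degree $d\geq 2$ is uniformly expanding on $J_k$ if and only if, for
some $\delta>0$, no $\delta$-pseudo-orbit starts at a critical point and ends in $J_k$.
\end{thm}

Two examples show the range of Theorem \ref{ThmEntropy}.

\vspace{2mm}
\noindent
{\bf Example 1.1.} For large $|c|$, the polynomial $w^m+c$ acts on its Julia set as the full shift on
$m$ symbols, and subshifts of finite type give isolated invariant sets. By Lind's theorem \cite{l},
every number allowed by part $(b)$ therefore occurs.

\vspace{2mm}
\noindent
{\bf Example 1.2.} An invariant circle in a Siegel disk has no periodic point, so isolation is needed.
A translation of infinite order on an elliptic curve has none either, so $X$ cannot be an arbitrary
complex manifold. For smooth maps, periodic points can grow superexponentially \cite{k}.

\vspace{2mm}
All the proofs rest on one observation. The number of closed orbits in $N$ does not change when a
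different perturbation is applied at each step, and each closed orbit contributes positively to this
number. Since automorphisms of $X$ turn any periodic pseudo-orbit into a closed orbit, pseudo-orbits
are controlled by true periodic points. For the entropy formula we combine this with Gromov's volume
argument \cite{g} and Yomdin's theorem \cite{y}.

We do not prove that the periodic points in Theorem \ref{ThmEntropy} can be chosen hyperbolic, nor that
true orbits can replace pseudo-orbits in Theorem \ref{ThmCrit}. Theorem \ref{ThmHyp} concerns
time-dependent perturbations and does not address the density of hyperbolicity.

\section{Preliminaries}

Let $N$ be an isolating neighborhood. The set $S=\Inv(N)$ is compact and $f(S)=S$. The letter $C$ denotes
constants independent of $n$. On $\PP^k$, the distance is the angle between lines. For $a\in X$ we use the
affine chart $\psi_a:T_aX\to X$ given by $\psi_a(v)=a+v$ in $\CC^k$ and by $\psi_a(v)=[z+v]$ in $\PP^k$.
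Here $z$ is a unit vector over $a$, and $T_a\PP^k$ is identified with $z^\perp$. For $s\in\CC$, let
$H_{a,s}$ be the automorphism of $X$ given in this chart by $v\mapsto e^sv$.

\begin{lem}\label{LemIsol}
For every open neighborhood $W$ of $S$, there are $\delta>0$ and $L\geq1$ such that every
$\delta$-pseudo-orbit $(x_j)_{|j|\leq L}$ in $N$ has $x_0\in W$.
\end{lem}

\begin{proof}
Otherwise, for each $L$ there is a $1/L$-pseudo-orbit $(x_j)_{|j|\leq L}$ in $N$ with $x_0\notin W$. A
diagonal subsequence converges to a full orbit in $N$ through a point outside $W$, which is impossible.
\end{proof}

We fix a small $\delta_0>0$ such that all bi-infinite $\delta_0$-pseudo-orbits in $N$ lie in one compact
subset $N_0$ of $\Int N$. Every $\delta_0$-perturbation is joined to $f$ by the geodesic homotopy. In
type (II), it therefore has degree $d$.

\begin{prop}\label{PropCount}
Any sequence $g_0,\dots,g_{n-1}$ of $\delta_0$-perturbations has finitely many closed orbits in $N$. The
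sum of their multiplicities is $P_n$.
\end{prop}

\begin{proof}
The closed orbits are the fixed points of
$$
\Phi(x_0,\dots,x_{n-1})=(g_{n-1}(x_{n-1}),g_0(x_0),\dots,g_{n-2}(x_{n-2})).
$$
Deform every $g_j$ to $f$ by the geodesic homotopy. At each stage, a fixed point in $N^n$ is a periodic
$\delta_0$-pseudo-orbit, so it lies in $N_0^n$. Hence the fixed point index of $\Phi$ on $(\Int N)^n$ does
not depend on the $g_j$.

In type (I), the fixed points in $(\Int N)^n$ form a compact analytic subset of an open set in $\CC^{kn}$,
so there are finitely many. In type (II), they correspond to fixed points of an endomorphism of degree
$d^n\geq2$, which cannot fix a curve pointwise. So again there are finitely many. The index of an isolated
fixed point of a holomorphic map is its multiplicity. Eliminating $x_1,\dots,x_{n-1}$ from the equations
identifies this multiplicity with that of the closed orbit. Taking all $g_j=f$ shows that the index is $P_n$.
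\end{proof}

\begin{lem}\label{LemClose}
Every periodic $\delta$-pseudo-orbit in $N$ is a closed orbit of a sequence of $\delta$-perturbations. If
$S\neq\emptyset$, then $P_n\geq 1$ for some $n$.
\end{lem}

\begin{proof}
There is a translation of $\CC^k$, or a unitary rotation of $\PP^k$, say $A_j$, which sends $f(x_j)$ to
$x_{j+1}$ and moves no point by more than $\dist(f(x_j),x_{j+1})$. Take $g_j=A_j\circ f$. Any forward orbit
in $S$ has two terms at distance less than $\delta_0$, and so gives a periodic $\delta_0$-pseudo-orbit.
Proposition \ref{PropCount} now yields the second assertion.
\end{proof}

Next we quote a result from Conley index theory.

\begin{thm}[Franks \& Richeson \cite{fr}, Theorems 3.7 and 3.8]\label{ThmFR}
Let $S$ be an isolated invariant set of a continuous map $f$ from an open subset of a manifold into the
manifold. There is a compact pair $N_2\subset N_1$, homeomorphic to a finite simplicial pair, with the
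following properties. The closure of $N_1\setminus N_2$ is an isolating neighborhood of $S$ and is disjoint
from $f(N_2)$. The map $f$ induces a continuous self-map $\bar f$ of $N_1/N_2$ which sends a neighborhood of
the base point to the base point.
\end{thm}

The following consequence is standard; compare Mrozek \cite{mr}.

\begin{lem}\label{LemRho}
Suppose $S\neq\emptyset$, and set $\rho=\limsup P_n^{1/n}$. Then $\rho\geq1$ and $P_n\leq C\rho^n$. Moreover,
$\rho$ is an algebraic integer with no conjugate of larger modulus.
\end{lem}

\begin{proof}
The periodic points of $\bar f$ are those of $f$ in $S$, near which $\bar f=f$, together with the base point,
which has index one for every iterate. By the Lefschetz--Hopf theorem, $P_n+1$ is an alternating sum of traces
of $n$-th powers of fixed integer matrices. Thus $P_n=\sum_i m_i\lambda_i^n$, where the $m_i$ are nonzero
integers and the $\lambda_i$ form a Galois invariant set of distinct nonzero algebraic integers. This set is
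nonempty by Lemma \ref{LemClose}. The poles of $\sum_{n\geq1}P_nz^n$ are the points $1/\lambda_i$, so
$\rho=\max|\lambda_i|\geq1$. Since $P_n\geq 0$, Pringsheim's theorem shows that $\rho$ is one of the $\lambda_i$.
\end{proof}

We use Yomdin's theorem in its local form.

\begin{thm}[Yomdin \cite{y}]\label{ThmY}
Let $\Phi$ be a $C^\infty$ self-map of a compact Riemannian manifold $M$, and let $\sigma:[0,1]^l\to M$ be
$C^\infty$. For every $\eta>0$, there are $\eps>0$ and $C$ such that, for all $y\in M$ and $n\geq1$, the
restriction of $\Phi^n\circ\sigma$ to
$$
\{t;\ \dist(\Phi^j(\sigma(t)),\Phi^j(y))\leq 2\eps\ \mbox{ for }0\leq j\leq n\}
$$
has $l$-dimensional volume at most $Ce^{\eta n}$, counted with multiplicity.
\end{thm}

Lastly we recall hyperbolicity for non-invertible maps. A compact set $\Lambda$ with $f(\Lambda)=\Lambda$ is
{\it hyperbolic} if, along each full orbit in $\Lambda$, there is a splitting $T_{x_j}X=E^s_j\oplus E^u_j$ as
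follows. It depends continuously on the full orbit, in the product topology. The derivative sends $E^s_j$ into
$E^s_{j+1}$, and $E^u_j$ isomorphically onto $E^u_{j+1}$. There are uniform constants $C$ and $\theta<1$ such that
$Df^m|_{E^s}$ and $(Df^m|_{E^u})^{-1}$ have norm at most $C\theta^m$.

For a full orbit $x=(x_j)$, consider the operator
$$
(\cL_xv)_j=v_j-Df(x_{j-1})v_{j-1}
$$
on bounded sequences $v_j\in T_{x_j}X$, with the supremum norm. The next lemma goes back to Mather \cite{m}; see
Henry \cite{h} for non-invertible maps. We include a proof because we need uniform constants.

\begin{lem}\label{LemMather}
The set $\Lambda$ is hyperbolic if and only if there is $K$ such that $\cL_x$ is invertible and
$\|\cL_x^{-1}\|\leq K$ for every full orbit $x$ in $\Lambda$.
\end{lem}

\begin{proof}
If $\Lambda$ is hyperbolic, the unique bounded solution of $\cL_xv=w$ is
$$
v_j=\sum_{m\geq0}Df^mw^s_{j-m}-\sum_{m\geq1}(Df^m|_{E^u})^{-1}w^u_{j+m},
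$$
and the projections onto $E^s$ and $E^u$ are bounded by compactness.

Conversely, choose $\gamma>0$ with $(e^\gamma-1)\sup_\Lambda\|Df\|\leq1/(2K)$. Conjugating $\cL_x$ by the weights
$e^{\gamma\min(|j|,m)}$ changes it by at most $1/(2K)$ in norm, whatever $m$ is. Let $w\in T_{x_0}X$, regarded as a
sequence supported at $j=0$. It follows that $v=\cL_x^{-1}w$ satisfies
\begin{equation}\label{EqDecay}
|v_j|\leq 2Ke^{-\gamma|j|}|w|.
\end{equation}
Let $E^s_0$ consist of the vectors with a bounded forward orbit, and $E^u_0$ of those with a bounded backward orbit
along $x$. The identity $w=v_0-Df(x_{-1})v_{-1}$ shows that these two spaces span $T_{x_0}X$. Since $\cL_x$ is
injective, they meet only in $0$, and bounded backward orbits are unique. Define $E^s_j$ and $E^u_j$ in the same way.
The invariance properties follow.

If $w\in E^s_0$, then $(v_j)_{j\geq0}$ is its forward orbit. If $w\in E^u_0$, then $(-v_j)_{j<0}$ is its backward
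orbit. So (\ref{EqDecay}) gives the exponential estimates. These estimates pass to limits, so both spaces are upper
semicontinuous in $x$. Being complementary, they are continuous.
\end{proof}

\section{Proofs of Theorems}

\subsection{Proof of Theorem \ref{ThmEntropy}}

The existence of a periodic point, the finiteness of $P_n$ and the invariance of $P_n$ under perturbation are
contained in Proposition \ref{PropCount} and Lemma \ref{LemClose}. A full orbit of a $\delta_0$-perturbation is a
$\delta_0$-pseudo-orbit, so $N$ remains isolating. In view of Lemma \ref{LemRho}, it remains to prove
\begin{equation}\label{EqMain}
h(f|_S)=\log\rho .
\end{equation}

We first treat type (I). Let $B_r$ be the open ball of radius $r$ about $0$ in $\CC^k$. Set
\begin{gather*}
W_n=\{x;\ f^j(x)\in\Int N\mbox{ for }0\leq j<n\},\qquad \varphi_n(x)=f^n(x)-x,\\
V_n=\{x\in W_n;\ \varphi_n(x)\in B_{\delta_0}\}.
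\end{gather*}
If $x,\dots,f^{n-1}(x)$ lie in $N$ and $|\varphi_n(x)|<\delta_0$, these points form a periodic $\delta_0$-pseudo-orbit,
so they lie in $N_0$. Hence $\varphi_n:V_n\to B_{\delta_0}$ is a proper holomorphic map. Counting the preimages of $0$
shows that its degree is $P_n$. Thus, with $\beta=dd^c|t|^2$,
\begin{equation}\label{EqDeg}
\int_{V_n}\varphi_n^*\beta^k=P_n\int_{B_{\delta_0}}\beta^k .
\end{equation}
Both inequalities in (\ref{EqMain}) come from this identity.

A set is {\it $(n,\eps)$-separated} if any two of its points satisfy $\dist(f^j(x),f^j(y))\geq\eps$ for some
$0\leq j<n$. In the next two lemmas, $\eps>0$ is smaller than $\delta_0/4$ and than the distance from $S$ to the
complement of $N$. Constants may depend on $\eps$.

\begin{lem}\label{LemGromov}
If $E\subset S$ is $(n,\eps)$-separated and $|\varphi_n|<\delta_0/4$ on $E$, then $\#E\leq Cn^kP_n$.
\end{lem}

\begin{proof}
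Let $\Gamma_n(x)=(x,f(x),\dots,f^n(x))\in\CC^{k(n+1)}$ and $u=|\Gamma_n|^2$. On $V_n$, the function $u$ is
plurisubharmonic and $0\leq u\leq Cn$. Choose smooth functions $\chi_0,\dots,\chi_k:B_{\delta_0}\to[0,1]$ with compact
support, such that $\chi_0=1$ on $B_{\delta_0/2}$ and $\chi_{i+1}=1$ on the support of $\chi_i$. Then
$dd^c\chi_i\leq C\chi_{i+1}\beta$. Set
$$
I_i=\int_{V_n}(\chi_i\circ\varphi_n)\,(dd^cu)^{k-i}\wedge\varphi_n^*\beta^i .
$$
Since $\varphi_n$ is proper, Stokes' theorem gives, for $i<k$,
$$
I_i=\int_{V_n}u\,dd^c(\chi_i\circ\varphi_n)\wedge(dd^cu)^{k-i-1}\wedge\varphi_n^*\beta^i\leq Cn\,I_{i+1}.
$$
By (\ref{EqDeg}), $I_k\leq CP_n$, and hence $I_0\leq Cn^kP_n$. So the complex manifold
$Z=\Gamma_n(V_n\cap\{|\varphi_n|<\delta_0/2\})$ has $2k$-dimensional volume at most $Cn^kP_n$.

The Euclidean balls of radius $\eps/2$ about the points $\Gamma_n(x)$, $x\in E$, are disjoint. Every point
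$(y_0,\dots,y_n)$ of such a ball has $y_j\in\Int N$ and $|y_n-y_0|<\delta_0/2$. Inside the ball, $Z$ is therefore the
closed $k$-dimensional submanifold given by $y_{j+1}=f(y_j)$, and it passes through the center. By Lelong's inequality,
its volume there is at least $\pi^k(\eps/2)^{2k}/k!$, independently of $n$.
\end{proof}

\begin{lem}\label{LemUpper}
$h(f|_S)\leq\log\rho$.
\end{lem}

\begin{proof}
For $l\geq1$, let $E_l$ be a maximal $(l,\eps)$-separated subset of $S\cap\{|\varphi_l|<\delta_0/4\}$. By Lemmas
\ref{LemGromov} and \ref{LemRho}, $\#E_l\leq Cl^k\rho^l$. Partition $S$ into $m$ pieces of diameter less than $\eps$.

We cut an orbit segment $x_0,\dots,x_{n-1}$ in $S$ into returning blocks. Put $i_1=0$. Given $i_a$, let $j_a\leq n-1$ be
the last index such that $x_{j_a}$ lies in the same piece as $x_{i_a}$. Put $i_{a+1}=j_a+1$, and stop when $j_a=n-1$. The
points $x_{i_a}$ lie in different pieces, so there are at most $m$ steps.

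For each $a$, record the length $l_a=j_a-i_a$ and the piece containing $x_{j_a}$. If $l_a\geq1$, then
$|\varphi_{l_a}(x_{i_a})|<\delta_0/4$. In this case, record also a point of $E_{l_a}$ whose orbit is $\eps$-close to
$x_{i_a},\dots,x_{j_a-1}$. Two segments with the same record are at distance less than $2\eps$ at all times. Since
$\sum l_a\leq n$ and $\rho\geq1$, there are at most $Cn^{m(k+1)}\rho^n$ records. This bounds the size of every
$(n,2\eps)$-separated subset of $S$, and $\eps$ is arbitrarily small.
\end{proof}

\begin{lem}\label{LemLower}
$\log\rho\leq h(f|_S)$.
\end{lem}

\begin{proof}
Write $h=h(f|_S)$ and fix $\eta>0$. Embed a cube $Q$ containing $U\cup f(U)$ isometrically in a large flat torus $T$. Let
$\tilde f:T\to T$ be a smooth map equal to $f$ near $N$. Apply Theorem \ref{ThmY} to $\Phi=\mathrm{id}\times\tilde f$ and to
$\sigma(x)=(x,x)$, $x\in Q$, and let $\eps$ be the resulting constant.

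We claim that $W_n$ is covered by at most $Ce^{n(h+\eta)}$ sets, in each of which any two orbits stay $\eps$-close at times
$0,\dots,n$. For some large $m$, there is a set $E\subset S$ with $\#E\leq e^{m(h+\eta)}$ such that every orbit segment of
length $m$ in $S$ is $\eps/4$-close to one starting in $E$. The points whose orbit segment of length $m$ is defined and
$\eps/2$-close to one starting in $E$ form a neighborhood $W$ of $S$. By Lemma \ref{LemIsol}, there is $L$ such that
$f^j(x)\in W$ whenever $x\in W_n$ and $L\leq j<n-L$. Describe the orbit of $x$ from time $L$ on by consecutive blocks of length
$m$, each labeled by a point of $E$. A bounded number of times at the two ends is left over. At these times, use a finite cover
of $Q$ by sets of diameter $\eps$. This proves the claim.

By Theorem \ref{ThmY}, the graph of $f^n$ over each of these sets has volume at most $Ce^{\eta n}$. The map $\varphi_n$ is
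$x\mapsto(x,f^n(x))$ followed by the fixed linear map $(x,y)\mapsto y-x$. So the left side of (\ref{EqDeg}) is at most a
constant times the volume of the graph of $f^n$ over $V_n$. We get $P_n\leq Ce^{n(h+2\eta)}$.
\end{proof}

This proves (\ref{EqMain}) in type (I). For type (II), let $\pi:\CC^{k+1}\setminus\{0\}\to\PP^k$ be the projection, $F$ a
homogeneous lift of $f$, and $G=\lim d^{-n}\log|F^n|$ its Green function. Recall that $G-\log|z|$ is a continuous function on
$\PP^k$ and that $G\circ F=dG$. The compact set $\tilde N=\pi^{-1}(N)\cap\{|G|\leq1\}$ is an isolating neighborhood for $F$,
with invariant set
$$
\tilde S=\pi^{-1}(S)\cap\{G=0\}.
$$
We regard $F$ as a map of type (I) near $\tilde N$.

Over a neighborhood of a fixed point of $f^n$, the map $F^n$ can be written as $(x,s)\mapsto(f^n(x),c(x)s^{d^n})$ with
$c\neq0$. The equation $s=c(x)s^{d^n}$ has $d^n-1$ nonzero roots, all simple. Hence each fixed point of $f^n$ in $S$ gives
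$d^n-1$ fixed points of $F^n$ in $\tilde S$ with the same multiplicity. The total is $(d^n-1)P_n$, and the result for type (I)
gives $h(F|_{\tilde S})=\log d+\log\rho$.

It remains to check that $h(F|_{\tilde S})=\log d+h(f|_S)$. The fibers of $\pi:\tilde S\to S$ are circles, and
$F(e^{i\theta}z)=e^{id\theta}F(z)$. So every fiber has entropy $\log d$, and the inequality $\leq$ is Bowen's
(\cite{b}, Theorem 17). For the other one, take an $(n,\eps)$-separated set in $S$. Over each of its points, choose
$z\in\tilde S$ and take all points $\zeta z$ with $\zeta^{d^{n-1}}=1$. Two distinct points in the same fiber differ, at some time
before $n$, by a nontrivial $d$-th root of unity. The resulting set is thus $(n,\eps')$-separated, with $\eps'$ independent of
$n$, and it is $d^{n-1}$ times larger. Theorem \ref{ThmEntropy} follows. \qed

\subsection{Proof of Theorem \ref{ThmHyp}}

We introduce a fourth condition.

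\vspace{2mm}
\noindent
$(H)$ There is $K$ such that, for every $n$ and every $n$-periodic orbit $x$ in $N$, the operator $\cL_x$ is invertible on
$n$-periodic sequences, with inverse of norm at most $K$.

\vspace{2mm}
\noindent
Here $n$ need not be the minimal period. The implication $(b)\Rightarrow(a)$ is trivial. Lemma \ref{LemMather} gives
$(a)\Rightarrow(H)$, since by uniqueness $\cL_x^{-1}$ preserves $n$-periodic sequences. We will show that $(H)$ implies $(b)$ and
$(c)$, and that $(c)$ implies $(H)$. The main step is the following.

\begin{prop}\label{PropShadow}
Assume $(H)$, and let $\delta>0$ be small. Every closed orbit in $N$ of a sequence of $\delta$-perturbations is simple, and stays
within $4K\delta$ of a periodic orbit of $f$ in $N$. In particular, every periodic $\delta$-pseudo-orbit in $N$ stays within
$4K\delta$ of a periodic orbit in $N$.
\end{prop}

\begin{proof}
Let $g_0,\dots,g_{n-1}$ be $\delta$-perturbations, and let $x$ be an $n$-periodic orbit of $f$ in $N$. On the ball $\|v\|\leq r$ in
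the space of $n$-periodic sequences $v_j\in T_{x_j}X$, define
$$
\Psi(v)_j=v_j-\psi_{x_j}^{-1}\circ g_{j-1}\circ\psi_{x_{j-1}}(v_{j-1}).
$$
Take $r$ so small that the points $\psi_{x_j}(v_j)$ lie in $N$. The zeros of $\Psi$ are then closed orbits in $N$. By Cauchy's
estimates, if $r$ and then $\delta$ are small enough, independently of $n$ and $x$, we have
$$
\|\Psi(0)\|\leq2\delta,\qquad\|D\Psi(v)-\cL_x\|\leq\frac1{2K}\quad\mbox{for }\|v\|\leq r.
$$
Assume also $16K\delta<r$. Then $v\mapsto v-\cL_x^{-1}\Psi(v)$ maps the ball into itself and contracts by the factor $1/2$. Its unique
fixed point has norm at most $4K\delta$, and $D\Psi$ is invertible there. So $x$ continues to a simple closed orbit $x^g$ within
$4K\delta$ of $x$.

Taking all $g_j=f$ shows that $x$ is simple, and that any other closed orbit of $f$ of length $n$ is at distance at least $r/2$ from
$x$ at some time. Thus $f$ has exactly $P_n$ closed orbits of length $n$ in $N$, and their continuations are distinct. By Proposition
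\ref{PropCount}, the sequence $(g_j)$ has no other closed orbit in $N$. The last assertion follows from Lemma \ref{LemClose}.
\end{proof}

\noindent
$(H)\Rightarrow(c)$. This is part of Proposition \ref{PropShadow}.

\vspace{2mm}
\noindent
$(H)\Rightarrow(b)$. The inclusion $\ovl{\Per(N)}\subset R(N)$ always holds, and Proposition \ref{PropShadow} gives the reverse one.
Let $x$ be a full orbit in $R(N)$, and fix $m$. As $\delta\to0$, periodic $\delta$-pseudo-orbits through $x_{-m}$ converge to $x$ at
the times $|j|\leq m$. By Proposition \ref{PropShadow}, $x$ is therefore a pointwise limit of $n_i$-periodic orbits $x^i$ in $N$.
Passing to multiples, we may assume $n_i\to\infty$. We identify the tangent spaces at $x^i_j$ and $x_j$ by isometries tending to the
identity.

If $v$ has finite support, extend it $n_i$-periodically, apply $(H)$ and let $i\to\infty$. This gives $\|v\|\leq K\|\cL_xv\|$. If $v$
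is only bounded, apply this to the sequence $v_j\max(0,1-|j-j_0|/m)$. We obtain
$$
|v_{j_0}|\leq K\Bigl(\|\cL_xv\|+\frac1m\|v\|\sup_N\|Df\|\Bigr).
$$
Letting $m\to\infty$ shows that $\|v\|\leq K\|\cL_xv\|$ for all bounded $v$.

Given a bounded sequence $w$, truncate it to $|j|\leq m$, extend it $n_i$-periodically, and solve the equation along $x^i$. The
solutions are bounded by $K\|w\|$. Let $i\to\infty$ and then $m\to\infty$ along diagonal subsequences. The limit is a bounded solution
of $\cL_xv=w$. By Lemma \ref{LemMather}, $R(N)$ is hyperbolic.

\vspace{2mm}
\noindent
$(c)\Rightarrow(H)$. In type (I), let $B$ be the ball $B_r$ and let $A_t$ be the translation by $t\in B$. In type (II), let $B$ be the
set of square matrices of size $k+1$ with operator norm less than $r$, and let $A_t$ be the projective map induced by $I+t$. Take
$r<1/2$ so small that all $A_t\circ f$ are $\delta$-perturbations, with $\delta\leq\delta_0$ as in $(c)$.

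Consider the pairs $(t,y)$, where $t\in B^n$ and $y$ is a closed orbit in $N$ of the sequence $(A_{t_j}\circ f)$. Their projection to
$B^n$ is proper. It is a local biholomorphism, because these closed orbits are simple and lie in $\Int N$. It is therefore a covering,
and $B^n$ is convex. So every $n$-periodic orbit $x$ of $f$ in $N$ extends to a holomorphic family $x(t)$ of closed orbits over $B^n$.

Let $w$ be an $n$-periodic sequence of tangent vectors along $x$ with $\|w\|\leq1$. Choose $\tau_j$ of norm at most one such that
$s\mapsto A_{s\tau_j}(x_{j+1})$ has velocity $w_{j+1}$ at $s=0$. The derivative $v$ at $s=0$ of the map $s\mapsto x(s\tau)$, $|s|<r$,
satisfies $\cL_xv=w$. It suffices to bound $v$ independently of $n$, $x$ and $w$, since a surjective operator on a finite-dimensional
space is invertible. In type (I), Cauchy's estimate gives the bound, because $x_j(s\tau)\in N$.

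In type (II), lift $x_0(s\tau)$ to a holomorphic map $y(s)$ into $\CC^{k+1}\setminus\{0\}$. The composition of the maps $(I+s\tau_j)F$
is homogeneous of degree $d^n$, and it sends $y(s)$ to $c(s)y(s)$ for a nonvanishing holomorphic function $c$. Dividing $y$ by a
$(d^n-1)$-th root of $c$, we obtain holomorphic lifts $z_j(s)$ of $x_j(s\tau)$ with
$$
z_{j+1}(s)=(I+s\tau_j)F(z_j(s)),\qquad j\in\ZZ/n\ZZ .
$$
There is a uniform constant $C\geq1$ with $C^{-1}|z_j|^d\leq|z_{j+1}|\leq C|z_j|^d$. Applying this to the largest and the smallest of
the $|z_j(s)|$ gives $C^{-1}\leq|z_j(s)|\leq C$. Cauchy's estimate now bounds $z_j'(0)$, and hence $v$. Theorem \ref{ThmHyp} follows. \qed

\subsection{Proofs of Corollaries \ref{CorNoCycle} and \ref{CorAccum}}

\begin{proof}[Proof of Corollary \ref{CorNoCycle}]
For an endomorphism of $\PP^k$, take $N=\PP^k$. For a regular polynomial map, take a closed ball $N$ about $0$ such that $|g(x)|>2|x|$
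for $x\notin\Int N$ and all polynomial maps $g$ of degree $d$ near $f$. Then $N$ is isolating and contains all bounded orbits in its
interior. In both cases,
$$
\ovl{\Per(N)}\subset\Omega\subset R(N).
$$
By Theorem \ref{ThmHyp}, Axiom A is thus equivalent to each of the conditions $(a)$, $(b)$ and $(c)$, and it implies $\Omega=R(N)$.
Condition $(c)$ is open: if it holds for $f$ with constant $\delta$, it holds for any $\delta/2$-perturbation with constant $\delta/2$.

Suppose there is a cycle, and let $x\in W^u(\Omega_i)\cap(W^s(\Omega_j)\setminus\Omega_j)$ realize one of its relations. Follow the
connecting orbits of the cycle, and use transitivity inside each basic set. For every $\delta$, this gives a periodic
$\delta$-pseudo-orbit in $N$ through $x$. Hence $x\in R(N)=\Omega$. But the basic sets are disjoint, compact and invariant, so
$\Omega\cap W^s(\Omega_j)=\Omega_j$. This is a contradiction.
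\end{proof}

\begin{proof}[Proof of Corollary \ref{CorAccum}]
Every orbit tends to $\Omega$, and hence to a single basic set. If $Y_i$ is not closed, its closure contains a point of
$W^s(\Omega_j)$ with $j\neq i$. The limit points of the orbit of this point lie in $A(Y_i)\cap\Omega_j$.

Suppose now that $Y_i$ is closed, and let $y\in A(Y_i)$. Write $y=\lim f^{n_l}(y_l)$, with $n_l\to\infty$ and $y_l\in Y_i$ converging to
a point of $Y_i$. Fix $\delta>0$. There is $m$ such that $f^m(y_l)$ is $\delta$-close to $\Omega_i$ for all large $l$. Jump from
$\Omega_i$ to $f^m(y_l)$, and follow the orbit of $y_l$, replacing $f^{n_l}(y_l)$ by $y$. Since $y_l\in W^s(\Omega_i)$, we can later jump
back to $\Omega_i$ and close up by transitivity. We obtain a periodic $\delta$-pseudo-orbit through $y$ which meets $\Omega_i$. By
Proposition \ref{PropShadow}, it stays within $4K\delta$ of a periodic orbit. For small $\delta$, the basic set containing this orbit
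must be $\Omega_i$. Letting $\delta\to0$ gives $y\in\Omega_i$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmDich}}

\noindent
$(a)$ If $R(N)$ is a finite union of hyperbolic periodic orbits, then $(P_n)$ is bounded, so $h(f|_S)=0$ by Theorem \ref{ThmEntropy}.
Next, Shub \& Sullivan \cite{ss} proved that if a fixed point of a $C^1$ map is an isolated fixed point of every iterate, then its
indices under the iterates are bounded. So $(P_n)$ is bounded whenever $\Per(N)$ is finite, and positive entropy forces infinitely many
periodic orbits.

Suppose finally that $h(f|_S)=0$. By (\ref{EqMain}) and Lemma \ref{LemRho}, there is $D$ with $P_n\leq D$ for all $n$. Taking common
periods shows that $\Per(N)$ is finite. By Theorem \ref{ThmHyp}, it suffices to prove that each of its points is hyperbolic.

Let $a\in\Per(N)$ have period $m$, and suppose $Df^m(a)$ has an eigenvalue $\lambda$ with $|\lambda|=1$. The map $g_s=H_{a,s}\circ f^m$
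fixes $a$, with derivative $e^sDf^m(a)$. For small $s$, it is the composition of the $\delta_0$-perturbations
$f,\dots,f,H_{a,s}\circ f$. For small $s\neq0$, its derivative at $a$ does not have the eigenvalue $1$. Choose a large prime $q>D$ and a
small $s_0\neq0$ such that $e^{s_0}\lambda$ is a primitive $q$-th root of unity.

Then $a$ is a simple fixed point of $g_{s_0}$ and a multiple fixed point of $g_{s_0}^q$. The latter is isolated by Proposition
\ref{PropCount}. For $s\neq s_0$ near $s_0$, the point $a$ is a simple fixed point of $g_s^q$. So $g_s^q$ has a second fixed point $b_s$,
which tends to $a$ as $s\to s_0$. Since $a$ is the only nearby fixed point of $g_s$, the point $b_s$ has exact period $q$. The $q$ points
of its orbit give $q$ distinct closed orbits of length $mq$ in $N$. By Proposition \ref{PropCount}, $P_{mq}\geq q>D$, a contradiction.

\vspace{2mm}
\noindent
$(b)$ We need the following standard fact; compare \cite{fr}, Section 3.

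\begin{lem}\label{LemClass}
A chain recurrence class $\cC$ has arbitrarily small isolating neighborhoods $N$ with the following property: for small $\eta>0$, every
periodic $\eta$-pseudo-orbit meeting $\cC$ lies in $N$. In particular, $\cC\subset R(N)$.
\end{lem}

\begin{proof}
Let $\cC_\delta$ be the set of intermediate terms of finite $\delta$-pseudo-orbits which start and end in $\cC$. It is open, and it
contains every periodic $\delta$-pseudo-orbit meeting $\cC$. Since $\ovl{\cC_\delta}\subset\cC_{2\delta}$, the compact sets
$\ovl{\cC_\delta}$ decrease to $\cC$ as $\delta\to0$. Let $(y_j)$ be a full orbit in $\ovl{\cC_\delta}$. There are $y',y''\in\cC_\delta$,
near $y_{-1}$ and $y_1$, such that $y',y_0,y''$ is a $\delta$-pseudo-orbit. Hence $y_0\in\cC_\delta$, and $\ovl{\cC_\delta}$ is isolating.
\end{proof}

If $\Inv(N)$ has positive entropy for all these $N$, then part $(a)$ gives the second alternative. Otherwise, for one of them, $R(N)$ is a
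finite union of hyperbolic periodic orbits. Then so is $\cC$, because it is forward invariant. Any two points of $\cC$ lie on periodic
$\eta$-pseudo-orbits in $N$, with $\eta$ arbitrarily small. By Proposition \ref{PropShadow}, each such pseudo-orbit stays within $4K\eta$ of
a single one of the finitely many periodic orbits in $N$. So $\cC$ is one orbit. \qed

\subsection{Proof of Theorem \ref{ThmCrit}}

We use two facts about $J=J_k$: it satisfies $f^{-1}(J)=J$, and the periodic points it contains are dense in it \cite{bd}.

\vspace{2mm}
\noindent
($\Rightarrow$) Choose $m$ with $\|(Df^m)^{-1}\|<1/4$ on $J$, and let $J(r)$ be the $r$-neighborhood of $J$. For small $r$, all inverse
branches of $f^m$ are defined on the $r$-balls centered on $J$. They send the centers into $J$ and contract by the factor $1/2$. Hence
$f^{-m}(J(r))\subset J(r/2)$. We may also assume that $f^{-i}(J(r))$ contains no critical point for $0\leq i<m$.

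Take $\delta$ so small that every $\delta$-pseudo-orbit of at most $m$ steps ends within $r/2$ of the corresponding iterate of its first
point. Then a $\delta$-pseudo-orbit of $m$ steps which ends in $J(r/2)$ also starts in $J(r/2)$. By induction, every $\delta$-pseudo-orbit
ending in $J$ starts in $f^{-i}(J(r))$ for some $0\leq i<m$. So it does not start at a critical point.

\vspace{2mm}
\noindent
($\Leftarrow$) We may assume $\delta$ small. Let $W$ be the set of initial points of $\delta$-pseudo-orbits, of at least one step, which end
in $J$. It is an open neighborhood of $J$ without critical points, and $\dist(f(y),W)<\delta$ implies $y\in W$. So $N=\ovl W$ is isolating,
and
$$
Y=\{y;\ \dist(f(y),N)\leq\delta/2\}
$$
is a compact subset of $W$. Choose $\delta'\leq\min(\delta/4,\delta_0)$ so small that no $\delta'$-perturbation has a critical point in $Y$.
Under any such perturbation, the preimage of the $\delta/4$-neighborhood of $N$ lies in $Y\subset N$.

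Let $x$ be a closed orbit in $N$ of $\delta'$-perturbations $g_0,\dots,g_{n-1}$, and let $g$ be their composition. By the above, the ball $B$
of radius $\delta/4$ about $x_0$ contains no critical value of any iterate of $g$. Let $h_m:B\to\PP^k$ be the inverse branch of $g^m$ which
fixes $x_0$. We bound these branches as in Ueda \cite{u}. Let $\tilde g$ be a homogeneous lift of $g$ with Green function $G_g$, and let
$\sigma$ be a holomorphic section of $\pi$ near $\ovl B$. Extracting a root as before, we find a lift $\tilde h_m$ of $h_m$ with
$\tilde g^m\circ\tilde h_m=\sigma$. Then $G_g\circ\tilde h_m=d^{-nm}G_g\circ\sigma$, so $|\tilde h_m|$ is bounded above and below
independently of $m$. By Cauchy's estimate, the sequence $Dg(x_0)^{-m}$ is bounded. Thus all eigenvalues of $Dg(x_0)$ have modulus at least one.

The same conclusion holds after replacing $g_{n-1}$ by $H_{x_0,s}\circ g_{n-1}$, with $s<0$ close to $0$. This multiplies the eigenvalues by
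$e^s<1$. Hence the original eigenvalues have modulus greater than one.

So all closed orbits in $N$ of $\delta'$-perturbations are repelling, and in particular simple. By Theorem \ref{ThmHyp}, $\ovl{\Per(N)}$ is
hyperbolic. At periodic points we have $E^s=0$, so $\|(Df^m)^{-1}\|\leq C\theta^m$ on $\Per(N)$, with uniform constants. This estimate passes
to the closure, which contains $J$. \qed

\end{document}
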